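\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Con}[Thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Di}{\mathbb D}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Dimer Models and the Sharp Rate of Convergence\\ to the Limit Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The variational principle of Cohn, Kenyon and Propp places the height function of a random tiling of a region of size $L$ within $o(L)$ of a deterministic limit shape. We prove that the distance is $O(\log L)$, and that this order is \emph{optimal}. The result holds for domino tilings, lozenge tilings and all periodic isoradial dimer models, with \emph{arbitrary boundary values}. It is uniform over the region, including the frozen boundary and its singularities, and it assumes no regularity of the limit shape.

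The proof attaches to a finite dimer model a holomorphic family of conformal structures, each uniformized by the exponential of a polynomial. The mountain pass levels of these polynomials are exactly subharmonic in the slope. This allows a direct comparison of the discrete model with the variational problem by the maximum principle.
\end{abstract}

\subsection*{Keywords}
Dimer models, limit shape, rigidity, Kasteleyn matrix, holomorphic motion, mountain pass.

\tableofcontents

\section{Introduction}

\subsection{An informal overview.}

A random dimer cover of a large planar region determines a random surface, the graph of its height function. After rescaling, this surface converges to the minimizer of a convex functional \cite{CKP,KOS,Ku}. Much is known about the minimizers. For natural polygons, the works of Kenyon and Okounkov \cite{KO07} and of Astala, Duse, Prause and Zhong \cite{ADPZ} describe them down to the cusps and tacnodes of their frozen boundaries.

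The variational principle, however, has an error $o(L)$ in a region of size $L$, and such an error hides all of this fine structure. It is therefore a basic question how accurately the minimizer describes a finite tiling. The equation of the minimizer degenerates at the frozen boundary, and for general boundary values this can happen on all scales at once. Accurate estimates have so far relied on special geometry and a separate analysis of each type of singular point.

We show that the error is logarithmic, with a constant that does not depend on the boundary values. Thus the limit shape is as accurate as any deterministic function can be. A single argument covers the liquid region, the facets and the frozen boundary.

\subsection{The variational problem for isoradial dimer models.}

Fix a doubly periodic edge-to-edge tiling of $\C$ by convex polygons, called \emph{cells}. They are coloured black and white, periodically, so that neighbours have different colours. We assume that each cell is inscribed in a unit circle whose centre lies in the interior of the cell. A side $e$ subtends an angle $2\pi\omega_e$ at the centre, and its weight is its length $c_e=2\sin\pi\omega_e$. These are the \emph{isoradial} dimer models of Kenyon \cite{K02}. They correspond to spectral curves of genus zero \cite[Section 5]{KO06}, that is, to the absence of gas phases. Squares give uniform domino tilings and equilateral triangles give uniform lozenge tilings.

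A \emph{dimer cover} of a union of cells is a set $M$ of interior sides containing exactly one side of each cell. A \emph{region} is a Jordan domain $\Om$ whose closure is a union of $n$ cells and has a dimer cover. We choose $M$ with probability proportional to $\prod_{e\in M}c_e$. The height function $H=H_M$ is defined on the vertices of the cells. Along a side $e$ from $v$ to $v'$,
\begin{equation}\label{height}
H(v')-H(v)=\eps_e\,(\mathbf 1_{e\in M}-\omega_e),
\end{equation}
where $\eps_e=1$ if the white cell is on the left and $\eps_e=-1$ otherwise. We fix $H$ at one boundary vertex. Its boundary values are then deterministic.

Let $N$ be the Newton polygon of the model, which is the set of possible slopes, and let $\sigma:N\to\R$ be its surface tension \cite{KOS}. A \emph{limit shape} in $\Om$ is a Lipschitz function $h$ with $\nabla h\in N$ a.e.\ which minimizes
\begin{equation}\label{functional}
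\int_\Om\sigma(\nabla h)\,dx
\end{equation}
among such functions with the same boundary values. It is determined by those values \cite[Proposition 4.5]{DS}.

Two parameters enter our estimate. The first is the discrepancy $\delta=\max|H-h|$ over the boundary vertices. The second is the \emph{winding} $W$ of $\Om$: the oscillation of a continuous branch of $\arg(y-x)$, as $x$ ranges over $\Om$ and $y$ runs once around $\partial\Om$. Note that $W\ge2\pi$.

In the usual situations both are bounded. For lozenges one can always have $\delta=0$, by linear interpolation of $H$. In any model one can have $\delta=O(1)$ if some cover of $\Om$ extends to the plane, by taking the boundary values of $x\mapsto\min_v\bigl(H(v)+\max_{s\in N}s\cdot(x-v)\bigr)$. The winding is bounded by an absolute constant if from each boundary point there is a ray that misses $\Om$.

\subsection{Results on the distance to the limit shape.}

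\begin{Thm}[Sharp variational principle]\label{main}
There is a constant $C$, depending only on the dimer model, with the following property. Let $\Om$ be a region with $n$ cells, let $h$ be a limit shape in $\Om$, and put $E=\log n+W+\delta$. Then
\[
\Pro\Bigl(\max_{v}|H(v)-h(v)|\ge CtE\Bigr)\le e^{-t^2E},\qquad t\ge1,
\]
where $v$ ranges over all vertices in $\overline\Om$. In particular $|\Ex H(v)-h(v)|\le CE$ for every $v$.
\end{Thm}

The theorem concerns a single finite region, whose boundary may be irregular on all scales. In the scaling limit it reads as follows.

\begin{Cor}\label{rate}
Let $h$ be any limit shape in a Lipschitz Jordan domain $U$. Let $\Om_L\subset LU$ be regions whose boundaries stay, as parametrized curves, within bounded distance of $L\partial U$. Assume that their boundary heights are within $O(\log L)$ of $Lh(\cdot/L)$. Then for each $A>0$ there is $C$ such that, for large $L$ and with probability at least $1-L^{-A}$,
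\[
\max_v\Bigl|\frac{H(v)}{L}-h\Bigl(\frac vL\Bigr)\Bigr|\le C\,\frac{\log L}{L}.
\]
\end{Cor}

The fine results of \cite{ADPZ} now pass to the random surface. For example, suppose that the liquid region of $h$ has frozen boundary. Let $z_0\in U$ be a regular point of that boundary, with inner normal $\mathbf n$, and let $h_{\rm aff}$ be the tangent plane of $h$ at $z_0$. The Pokrovsky--Talapov law of \cite{ADPZ} says that $|h-h_{\rm aff}|(z_0+\tau\mathbf n)\asymp\tau^{3/2}$ for small $\tau>0$. It persists for the tiling itself, down to the Airy scale $L^{1/3}$ up to a logarithm.

\begin{Cor}\label{PT}
In this situation, and with the probability of Corollary \ref{rate}, the vertex $v_t$ nearest to $Lz_0+t\mathbf n$ satisfies
\[
|H(v_t)-Lh_{\rm aff}(v_t/L)|\asymp t^{3/2}L^{-1/2}\quad\text{for all}\quad CL^{1/3}(\log L)^{2/3}\le t\le L/C.
\]
\end{Cor}

Finally, the logarithm cannot be removed, even if $h$ is replaced by some other function.

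\begin{Thm}[Optimality]\label{sharp}
For domino tilings there are $c>0$ and regions with $n\to\infty$, with $W$ and $\delta$ bounded, such that $\Pro(\max_v|H(v)-F(v)|\ge c\log n)\to1$ for any choice of deterministic functions $F$.
\end{Thm}

We do not treat models with gas phases. The obstacle is described in Section \ref{sec:conj}.

\subsection{Roadmap.}

Section \ref{sec:methods} explains the method and its relation to earlier work, and Section \ref{sec:prelim} collects known facts. Section \ref{sec:osc} expresses the law of one height through the signs of a null vector of a Kasteleyn matrix. In Sections \ref{sec:conf} and \ref{sec:rot} we replace this null vector by a holomorphic family of polynomials. Section \ref{sec:pass} compares the polynomials with the limit shape and completes the proofs.

\section{Methods from Geometric Function Theory}\label{sec:methods}

\subsection{From the Kasteleyn matrix to a family of polynomials.}

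The generating polynomial of the height at a vertex $x_0$ has only negative roots. We show that the number of roots in a disc can be read off from the signs of a real discrete holomorphic function, as in Sturm's oscillation theorem. These signs define a deterministic function $\theta$ on $\Om$, the \emph{nodal height}. The task becomes to show that $\theta$ is close to $h$.

The slopes in $N^\circ$ have a harmonic parametrization $s(p)$, $p\in\Di$. In this coordinate the Euler--Lagrange equation says that the critical values of $h(x)-s(p)\cdot x$ are harmonic in $p$. The function $\theta$ satisfies no such equation. For each $p$, however, the null vector defines a Riemann surface, and its uniformization produces a polynomial $P_p$ and a homeomorphism $\chi_p$ with
\begin{equation}\label{idea}
\tfrac1\pi\im P_p(\chi_p(x))=\theta(x)-s(p)\cdot x+O(\log n).
\end{equation}
The error is the rotation of $\chi_p$. Since $P_p$ depends holomorphically on $p$, its mountain pass levels are subharmonic in $p$, with no error at all. So is their largest excess over the corresponding levels for $h$. When $s(p)$ is near $\partial N$, this excess is controlled by the boundary heights. The maximum principle then controls it for every slope. The error in \eqref{idea} is paid only a bounded number of times, which is why the final bound is sharp.

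\subsection{Relation to earlier work.}

Concentration of $H$ around its mean, on the scale $\sqrt L$, is due to Cohn, Elkies and Propp \cite{CEP}. The difficulty lies in locating the mean. For lozenges, Caputo, Martinelli and Toninelli \cite{CMT} obtained polylogarithmic bounds for almost planar boundary heights. Huang \cite{H1} and Aggarwal and Huang \cite{AH} obtained the bound $L^\eps$ for lozenge tilings of strips and polygons, under assumptions on the singularities of the frozen boundary and using \cite{ADPZ}. This was the main input in their proof of edge universality. They also locate the extreme level lines, which we do not. Recently Huang \cite{H2} approximated the inverse Kasteleyn matrix on a class of lozenge polygons and proved convergence to the Gaussian free field.

Several of our tools come from elsewhere. The surfaces of Section \ref{sec:conf} are versions of the T-graphs of Kenyon and Sheffield \cite{KS}, and the relation between heights and winding goes back to that work; see also \cite{K08,BLR,CLR}. Lemma \ref{real} is a relative of the Harnack property of spectral curves \cite{KOS}, and we include a proof for completeness. Uniformization by $\int e^{P}dz$ is due to Nevanlinna \cite{Ne}. It appears in the theory of stability conditions in \cite{HKK}, and that theory suggested our comparison of mountain pass levels. The harmonicity of critical values is the tangent plane principle of Kenyon and Prause \cite{KP}. The use of a holomorphic parameter to control rotation is in the spirit of \cite{AIPS}.

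\section{Terminology and Preliminary Results}\label{sec:prelim}

Constants $C$ and implied constants depend only on the dimer model. Since always $|H-h|\le Cn+\delta$, we may assume that $n$ is large. We put $r=1-1/n$, and we identify cells with their centres.

\subsection{Turning of simple curves.}

Let $T(\gamma)$ denote the total signed turning of the tangent of a piecewise smooth curve $\gamma$, and let $\Delta$ denote the increment of a function along the curve. For a simple arc from $x$ to $y$, Hopf's secant argument \cite{Ho} gives $T(\gamma)=\Delta\arg(\cdot-x)+\Delta\arg(y-\cdot)$. Hence, for a simple polygonal arc in $\overline\Om$ and a point $x_0\in\Om$,
\begin{align}
T(\gamma)-\Delta\arg(\cdot-x_0)&=O(W)&&\text{if $\gamma$ joins $x_0$ to $\partial\Om$,}\label{hopf1}\\
|T(\gamma)|+|\Delta\arg(\cdot-x_0)|&=O(W)&&\text{if $\gamma$ has both ends on $\partial\Om$ and avoids $x_0$.}\label{hopf2}
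\end{align}
For the last term, note that $\gamma$ is homotopic in $\overline\Om\setminus\{x_0\}$ to an arc of $\partial\Om$. We also use the following form of the Umlaufsatz. If a simple curve tends to infinity at both ends, with limiting tangent directions, then
\begin{equation}\label{umlauf}
|T(\gamma)|\le\pi .
\end{equation}

\subsection{Harmonic coordinates for the slopes.}

The vertices of a black cell $b$ have the form $b+a$, with $a$ in a finite set $\mathcal A$ of unit vectors. Across the side from $b+a$ to $b+a'$ lies the white cell $w=b+a+a'$. For $p\in\Di$ let $Q_b(p)$ be the polygon with vertices $a/(1-pa)$. It is again convex and inscribed in a circle. Its side $e$ subtends the angle $2\pi\omega_e(p)$, where $\omega_e(p)$ is the harmonic measure at $\bar p$ of the arc from $a$ to $a'$.

Define $L_p$ on centres and vertices by
\[
L_p(v)-L_p(b)=-\log\bigl(1-p(v-b)\bigr),\qquad L_p(w)-L_p(v)=-\log\bigl(1-p(w-v)\bigr),
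\]
whenever $v$ is a vertex of the black cell $b$ or of the white cell $w$, and let $L_p$ vanish at one fixed vertex. This is the logarithm of the discrete exponential of \cite{K02}. The side of $Q_b(p)$ which faces $w$ is the vector
\begin{equation}\label{side}
(a'-a)\exp\bigl(L_p(w)-L_p(b)\bigr).
\end{equation}
The increments of $L_p$ are periodic, so $L_p(x)$ is the sum of a periodic function and $\ell(p)\cdot x$, where $\ell:\Di\to\C^2$ is holomorphic. Put $s(p)=-\frac1\pi\im\ell(p)$. Since $|\arg(1-pa)|<\pi/2$,
\begin{equation}\label{ImL}
\im L_p(x)=-\pi\, s(p)\cdot x+O(1)\qquad\text{uniformly in }p\in\Di .
\end{equation}
One checks that $s(p)$ is the slope of the function obtained from \eqref{height} on replacing $\mathbf 1_{e\in M}$ by $\omega_e(p)$. The numbers $\omega_e(p)$ are the edge probabilities of a Gibbs measure \cite{K02}, and by \eqref{side} its magnetic field is given by $\re\ell(p)$. We use the following standard consequence; see \cite{KOS}, \cite[Section 5]{KO06} and \cite[Theorem 1]{KO07}. These are the harmonic coordinates of \cite{ADPZ}.

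\begin{Prop}\label{coord}
The function $\sigma$ is continuous on $N$, and real analytic with positive definite Hessian in $N^\circ$. The map $s:\Di\to N^\circ$ is a harmonic diffeomorphism, with piecewise constant boundary values that jump at the points $\bar a$, $a\in\mathcal A$. Up to a nonzero constant factor and an additive constant, $\nabla\sigma(s(p))$ is $\re\ell(p)$ rotated by a right angle.
\end{Prop}

\begin{Cor}\label{legendre}
Let $h$ be a smooth local solution of $\operatorname{div}\nabla\sigma(\nabla h)=0$, and let $x(p)$ be a nondegenerate critical point of $h(x)-s(p)\cdot x$. Then the critical value $c(p)$ is harmonic in $p$.
\end{Cor}

\begin{proof}
We have $\pi\,dc=\im(x\cdot d\ell)$. The equation says that $\re\ell\cdot dx$ is closed, so $\re(x\cdot d\ell)$ is closed too. Thus $x\cdot\ell'(p)\,dp$ is closed, and its coefficient is holomorphic.
\end{proof}

\subsection{Zigzag paths.}

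A \emph{zigzag} is a bi-infinite path of cells which leaves each black cell through the side following its entry side, counterclockwise, and each white cell through the side preceding it. It cuts off one corner of each cell. In the black cells this corner is always $b+a$ with the same $a\in\mathcal A$. The broken line through the centres is periodic, and it is a graph over the direction $ia$. For each $a$ we fix one such zigzag, together with its translates by periods, and let $d_a$ be its asymptotic direction.

\begin{Lem}\label{zigzag}
Let $|p|=r$, and let $a$ be a point of $\mathcal A$ nearest to $\bar p$. Then the angle of $Q_b(p)$ at the corner corresponding to $a$ is $O(1/n)$, and
\begin{equation}\label{normal}
(s'-s(p))\cdot d_a\ge-C/n\qquad\text{for all }s'\in N.
\end{equation}
As $a$ goes round the circle, $d_a$ runs through the inner normals of the sides of $N$ in cyclic order, possibly with repetitions.
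\end{Lem}

\begin{proof}
If $e,e'$ are the two sides at the corner, the angle is $\pi(1-\omega_e(p)-\omega_{e'}(p))$. This is $\pi$ times the harmonic measure of an arc whose distance from $\bar p$ is bounded below, so it is $O(1/n)$.

Consider the difference of the height functions built from $\omega(p')$ and from $\omega(p)$. Along the left bank of the zigzag it changes, at each black cell, by $(\omega_e+\omega_{e'})(p)-(\omega_e+\omega_{e'})(p')\ge-C/n$. This gives \eqref{normal} for $s'=s(p')$, and hence on $N$. Letting $n\to\infty$, we see that $d_a$ is the inner normal of $N$ along the jump of $s$ at $\bar a$. These jumps traverse $\partial N$ in cyclic order.
\end{proof}

\section{An Oscillation Theorem for the Kasteleyn Matrix}\label{sec:osc}

Fix an interior vertex $x_0$ and a simple path of sides from $\partial\Om$ to $x_0$. Put $\tau_e=\eps_e$ on this path and $\tau_e=0$ elsewhere, so that $H(x_0)=\text{const}+\sum_{e\in M}\tau_e$. Let $H_{\min}$ be the least possible value of $H(x_0)$. For weights $y_e\ge0$ put
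\[
Z_y(t)=\sum_M t^{H_M(x_0)-H_{\min}}\prod_{e\in M}y_e .
\]
Let $G$ be the adjacency graph of the cells of $\Om$. Its edges are the interior sides. A choice of signs on the edges of a plane bipartite graph satisfies the \emph{Kasteleyn condition} at a face with $2j$ edges if their product is $(-1)^{j+1}$.

\subsection{Roots and null vectors.}

\begin{Lem}\label{real}
If $Z_y\not\equiv0$, then all its roots lie in $(-\infty,0]$.
\end{Lem}

\begin{proof}
Delete from $G$ the edges of weight zero, and then those in no perfect matching. Up to sign and a power of $t$, $Z_y$ is the product over the components of $\det K(t)$, where $K(t)$ is a Kasteleyn matrix with entries $\pm y_et^{\tau_e}$. Suppose that one factor has a nonreal root. Then it is not a monomial, so $x_0$ lies in a bounded face of that component.

The matrix is fully indecomposable. Hence, as polynomials in the $y_e$ and $t^{\pm1}$, its cofactors are nonzero and its determinant is irreducible (Frobenius; see \cite[Section 9.2]{BR}). So the resultants in $t$ of the determinant with the cofactors do not vanish identically. After a small change of the weights we have a nonreal root at which no cofactor vanishes, and so a null vector $\varphi$ on the black vertices without zero entries.

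At each white vertex $w$ the numbers $k_e=K(w,b)\varphi(b)$, in cyclic order, are the sides of a closed polygon. Its angles $|\arg(-k_{e'}/k_e)|\in[0,\pi]$ add up to at most $\pi(\deg w-2)$. If the component has $\mathsf e$ edges and $\mathsf w$ white vertices, the total of all angles is thus at most $\pi(\mathsf e-2\mathsf w)$. Now group the angles by faces. Around a bounded face the product of the ratios $-k_{e'}/k_e$ is negative, so the angles there add up to at least $\pi$. The one exception is the face containing $x_0$, where the product is nonreal and the sum is positive. There are $\mathsf e-2\mathsf w+1$ bounded faces, a contradiction.
\end{proof}

Add to $G$ one black vertex $b_\infty$, joined to the white cells across their boundary sides, and call the result $G^+$. Its faces are the interior vertices of $\Om$ and the arcs of $\partial\Om$ between consecutive white boundary sides.

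Every nonempty set $S$ of white vertices has at least $|S|+1$ neighbours in $G^+$. Indeed, it has at least $|S|$ neighbours in $G$. If it had exactly $|S|$ and no boundary side, then, since the $\omega_e$ add up to $1$ around each cell, $S$ and its neighbours would form a finite component of the infinite graph.

Choose signs $\kappa_e$ on $G^+$ which satisfy the Kasteleyn condition at all faces other than $x_0$. The number of vertices is odd, so by Euler's formula the condition fails at $x_0$. Therefore the matrix with entries $\kappa_ey_e$, with the column $b_\infty$ removed, has determinant $\pm Z_y(-1)$.

For $\lambda\in\R$ consider the matrix of $G^+$ with entries $\kappa_ey_e\exp(\lambda\tau_e)$, summed over parallel edges. Its signed maximal minors form a null vector $\varphi$ on the black vertices. For an edge $e$ with black end $b$ put
\[
k_e=\kappa_ey_e\exp(\lambda\tau_e)\,\varphi(b).
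\]
These real numbers add up to zero around each white cell.

\begin{Lem}\label{generic}
There are weights $y_e\in[c_e,(1+\frac1n)c_e]$ such that $\bigl|\log|\sum_{e\in I}k_e|\bigr|\le n^C$ for all integers $|\lambda|\le n$ and all nonempty proper subsets $I$ of the sides of a white cell.
\end{Lem}

\begin{proof}
Up to sign, the sum is the determinant of the square matrix obtained by splitting the white vertex in two, one half keeping the edges in $I$. It is affine in each variable $y_e\exp(\lambda\tau_e)$ and its coefficients are $\pm1$. It is not identically zero, by Hall's theorem and the count of neighbours above.

Choose the $y_e$ independently and uniformly. For one variable $\xi=y_e\exp(\lambda\tau_e)$ we have $\Ex\log|\alpha\xi+\beta|\ge\log\max(|\alpha|,|\beta|)-Cn$. Integrating one variable at a time, we find that each logarithm in the statement has mean at least $-Cn^2$. Each is at most $Cn^2$, and there are $O(n^2)$ of them. For some choice their sum is at least $-Cn^4$, and then so is each term, with a larger $C$.
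\end{proof}

We fix these weights. They change the probability of any cover by at most a factor $2$. Write the roots of $Z_y$ as $-e^{\lambda_i}$, and set
\[
\nu(\lambda)=H_{\min}+\#\{i:\lambda_i<\lambda\}.
\]
Theorem \ref{main} will follow from a deterministic estimate.

\begin{Thm}\label{count}
For all integers $\lambda$ we have $|\nu(\lambda)-h(x_0)|\le CE_\lambda$, where $E_\lambda=(1+|\lambda|)E$.
\end{Thm}

This is trivial for $|\lambda|>n$. From now on $\lambda$ is a fixed integer with $|\lambda|\le n$.

\subsection{The nodal height.}

Call a corner of a white cell \emph{flat} if $k_e$ has the same sign on its two sides.

\begin{Lem}\label{tight}
Each white cell has exactly two corners that are not flat. The face $x_0$ contains no flat corner, and every other face of $G^+$ contains exactly one.
\end{Lem}

\begin{proof}
There are at least two sign changes around each white cell. So there are at most $\mathsf e-2\mathsf w$ flat corners, where $\mathsf e$ and $\mathsf w$ now refer to $G^+$. The Kasteleyn condition makes the number of flat corners odd in each face other than $x_0$, and there are $\mathsf e-2\mathsf w$ such faces.
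\end{proof}

Thus the $k_e$ around a white cell are the sides of a convex polygon flattened to a segment. Let $\alpha$ be the angle of a corner in the plane. Put $\alpha^*=\alpha$ for black corners, $\alpha^*=\pi$ for flat corners, and $\alpha^*=0$ for the other white corners. Let $\psi$ be the multivalued function on midpoints of sides which increases by $\alpha-\alpha^*$ whenever we pass a corner, going counterclockwise around its cell.

The angle between sides $e$ and $e'$ is
\begin{equation}\label{angle}
\alpha=\pi(\tfrac12-\omega_e)+\pi(\tfrac12-\omega_{e'}).
\end{equation}
So at an interior vertex the black and the white angles each add up to $\pi$. By Lemma \ref{tight}, the only period of $\psi$ is $-\pi$, around $x_0$. Hence
\begin{equation}\label{theta}
\pi\theta=\psi+\tfrac12\arg(\cdot-x_0)
\end{equation}
is single valued. We extend $\theta$ to a continuous function on $\overline\Om$ with bounded oscillation on each cell. This is the nodal height.

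\begin{Thm}[Oscillation theorem]\label{sturm}
With a suitable additive constant, $\theta=H+O(W)$ at the boundary vertices and $\theta(x_0)=\nu(\lambda)+O(W)$.
\end{Thm}

\begin{proof}
$1^\circ$. Follow an arc $\gamma$ of $\partial\Om$ counterclockwise. At a vertex, $\psi$ increases by the sum of the white angles there, minus $\pi$ for each flat corner. The white and black angles together give $\pi$ minus the turning of $\gamma$. By \eqref{angle}, white minus black gives $\sum\pi\eps_e(\frac12-\omega_e)$, summed over the two boundary sides at the vertex. Adding up,
\[
\Delta\psi=-\tfrac12T(\gamma)-\pi\sum_{e\subset\gamma}\eps_e\omega_e+\pi\,\#\{\text{white sides}\}-\pi\,\#\{\text{flat corners}\}+O(1).
\]
The two counts differ by $O(1)$, by Lemma \ref{tight}. Hence
\begin{equation}\label{psiH}
\Delta\psi=\pi\Delta H-\tfrac12T(\gamma)+O(1),
\end{equation}
and \eqref{hopf2} gives the first claim.

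$2^\circ$. We find a cover with height $\nu(\lambda)$ at $x_0$. Let $k$ be the matrix of $G^+$ with entries $k_e$, and let $k^\circ$ be this matrix without the column $b_\infty$. It is invertible, since $\varphi$ has no zero entry. Each row of $k$ is a positive combination of rows which have $+1$ on one positive edge and $-1$ on one negative edge. By multilinearity, some choice $k^F$ of such rows has nonzero determinant. The chosen edges then form a spanning tree $F$ of $G^+$. Root it at $b_\infty$, and match each white vertex with its only child. This gives a cover $M_F$, the only one contained in $F$.

Put $k_u=(1-u)k+uk^F$. We claim that $k_u^\circ$ is invertible for $0\le u<1$. A left null vector $g$ of $k_u^\circ$ also annihilates the column $b_\infty$, because the rows of $k_u$ add up to zero. The flow $g(w)(k_u)_e$ is then divergence free, so it is the gradient of a function $Y$ on the faces.

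Each face $f\ne x_0$ has one flat corner, in some white cell $w$. Of the two sides at this corner, assign to $f$ the one further from the edge of $F$ in their run of equal signs. This is a bijection onto the edges outside $F$. These form the dual tree, so the edge assigned to $f$ is its first step towards $x_0$ in that tree. Suppose that $Y$ is maximal at $f$. The increments of $Y$ along the two sides of the flat corner, taken in the same sense around $w$, have the same sign. Hence $g(w)=0$, and $Y$ is maximal at the next face too. So $Y$ attains its maximum at $x_0$, and likewise its minimum. Thus $g=0$, which proves the claim.

Now $\det k_u^\circ=\pm Z_{|k_u|}(-1)$ is nonzero for $0\le u\le1$. By Lemma \ref{real}, $Z_{|k_u|}$ has no root on the unit circle, so the number of its roots in $\Di$ does not depend on $u$. For $u=0$ it is a multiple of $Z_y(e^\lambda t)$, and for $u=1$ it is a monomial. We conclude that $H_{M_F}(x_0)=\nu(\lambda)$.

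$3^\circ$. Follow $F$ from a black cell at $x_0$ to the root. Let $\gamma$ be the broken line which starts at $x_0$, passes through the centres, and ends at the midpoint of a boundary side. In a cell entered through $e$ and left through $e'$, it turns by
\[
\pi\Bigl(\omega_e+\omega_{e'}+2\sum\omega_{e''}-1\Bigr),
\]
where $e''$ runs over the other sides of the cell to the right of $\gamma$. These sides form a walk which avoids $M_F$. Let $T_{\rm w}$ and $T_{\rm b}$ be the total turning in the white and in the black cells. Then \eqref{height} gives $T_{\rm w}-T_{\rm b}=-2\pi\Delta H_{M_F}+O(1)$.

In each white cell the entry and exit sides have opposite signs, so exactly one corner to the right of $\gamma$ is not flat. Thus $\Delta\psi=-T_{\rm w}$. Since $T(\gamma)=T_{\rm w}+T_{\rm b}$, we obtain \eqref{psiH} again, now for $H_{M_F}$. The second claim follows from \eqref{hopf1}, \eqref{theta} and the first two steps.
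\end{proof}

From now on we write
\[
f_p(x)=\theta(x)-s(p)\cdot x,\qquad g_p(x)=h(x)-s(p)\cdot x .
\]
By Theorem \ref{sturm}, $f_p=g_p+O(E)$ within bounded distance of $\partial\Om$.

\section{Conformal Structures and Polynomials}\label{sec:conf}

\subsection{The surfaces $X_p$.}

Let $|p|\le r$. Number the boundary sides $e_1,\dots,e_m$ counterclockwise, with $e_k$ going from $v_k$ to $v_{k+1}$. We build a surface from three kinds of pieces.

a) For each black cell take the polygon $Q_b(p)$.

b) For each white cell take the flattened polygon with sides $k_e$. This is a segment, with the positive sides on one bank and the negative sides on the other. By Lemma \ref{generic}, its corners are distinct points.

c) For each boundary side take an \emph{end}. This is the lower half-plane with the two half-helicoids $\{\rho e^{i\vartheta}:\vartheta\le-\pi\}$ and $\{1+\rho e^{i\vartheta}:\vartheta\ge0\}$ attached along $(-\infty,0)$ and $(1,\infty)$. Its only side is its \emph{base} $(0,1)$.

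Glue corresponding sides by linear maps, respecting orientation, and delete the points $v_k$. Call the result $X_p$. With nondegenerate white polygons this would be a topological plane, and flattening them does not change that.

The gluing maps are similarities. So away from the interior vertices $X_p$ has conformal coordinates $\Phi$, defined up to $\Phi\mapsto A\Phi+B$. By \eqref{side}, the holonomy and the total angle at an interior vertex $v$ do not depend on $p$. The angle is $2\pi$ for $v\ne x_0$ and $\pi$ for $v=x_0$, by Lemma \ref{tight}. The dilation factor is the alternating product of the numbers $y_e\exp(\lambda\tau_e)/c_e$ around $v$. Its logarithm is $O(1/n)$, except at $x_0$, where it is $\pm\lambda+O(1/n)$. Hence the conformal structure extends across $v$, with $\Phi=z^{1+\gamma_v}$ in a local coordinate, and
\begin{equation}\label{gamma}
\re\gamma_{x_0}=-\tfrac12,\qquad\re\gamma_v=0\ \ (v\ne x_0),\qquad\sum_v|\gamma_v|\le C(1+|\lambda|).
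\end{equation}

The angles and side ratios of $Q_b(p)$ are at least $n^{-C}$. By Lemma \ref{generic} we can therefore choose $J\le n^C$ such that, in the pieces meeting at any vertex, all ratios of distances between corners are at most $e^{J/2}$.

Near $v_k$ normalize $\Phi$ so that the base of the $k$th end is $(0,1)$, and put $\xi_k=\log\Phi$. This gives conformal embeddings into $X_p$ of four half-planes, none of which contains a vertex:
\begin{equation}\label{charts}
\{\re\xi_k<-J\},\qquad\{\im\xi_k<0\},\qquad\{\re\xi_k>1\},\qquad\{\im\xi_k>C\}.
\end{equation}
The first is the helicoid of points close to $v_k$. The second and third lie in the $k$th end. The fourth is reached by continuation through the first, and lies in the $(k-1)$st end. In the upper part of the third we have $\xi_{k+1}=\xi_k+O(J)$.

We also need a copy of $G$ in the surface, which we call the \emph{skeleton}. In $X_0$ mark distinct points, one in the middle third of each side, away from the corners on the opposite bank. In a black polygon join the centre to the marked points. On a white segment take the interval spanned by the marked points. Lead it around each corner on it by a semicircle on the opposite bank, of relative radius $e^{-J}$. Finally, add a \emph{spur} in the $k$th end. It goes from the marked point of the base straight down to the ray $\im\xi_k=-\pi/4$, and then along this ray to the point $q_k$ where $\re\xi_k=-10\Lambda$. The number $\Lambda$ is chosen in Proposition \ref{poly}.

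Triangulate the black polygons by diagonals. The piecewise affine maps $Q_b(0)\to Q_b(p)$ and the identity on the other pieces form a quasiconformal map $X_0\to X_p$. We use it to transport the skeleton. For a point $q$ of the skeleton, $f_p(q)$ means the value of $f_p$ at the centre of its cell.

\begin{Lem}\label{turning}
Let $\gamma$ be the broken line through the centres of a simple path of cells. The corresponding path in the skeleton of $X_p$ is simple, and its turning in the coordinates $\Phi$ is
\begin{equation}\label{Tflat}
T_\Phi=T(\gamma)-\tfrac12\Delta\arg(\cdot-x_0)+\pi\Delta f_p+O(1).
\end{equation}
If $p$ and $a$ are as in Lemma \ref{zigzag}, then $\Delta f_p\ge-C$ along any piece, contained in $\Om$, of a zigzag belonging to $a$.
\end{Lem}

\begin{proof}
Consider a simple arc which crosses a convex polygon, meeting the sides $e$ and $e'$ perpendicularly. Its turning is $-\pi$ plus the sum of the exterior angles passed counterclockwise from $e$ to $e'$. The same holds for a flattened polygon. If the sides are crossed at other angles, the corrections cancel between consecutive cells. For $p=0$ this gives $T_\Phi=T(\gamma)+\Delta\psi+O(1)$. By \eqref{side}, passing to $p$ adds $\im(L_p(w')-L_p(w))$ in a black cell lying between $w$ and $w'$. These terms telescope, and \eqref{ImL} and \eqref{theta} give \eqref{Tflat}.

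Along a zigzag the first two terms on the right of \eqref{Tflat} are bounded. On the left, each white cell contributes $0$ or $\pi$, and each of the at most $n$ black cells contributes $O(1/n)$, by Lemma \ref{zigzag}.
\end{proof}

\subsection{Uniformization.}

Let $z$ be a conformal map of $X_p$ onto $\Di$ or $\C$, and let $z_v$ be the images of the interior vertices. The expression $\Phi''/\Phi'$ does not depend on the choice of $\Phi$. Hence there is a holomorphic function $P$ on $X_p$, unique up to a constant, such that locally
\begin{equation}\label{SC}
\frac{d\Phi}{dz}=\text{const}\cdot e^{P(z)}\prod_v(z-z_v)^{\gamma_v}.
\end{equation}

\begin{Prop}\label{poly}
The surface $X_p$ is conformally $\C$, and $P$ is a polynomial of degree $m$. There are $\Lambda\le n^C$, independent of $p$, and a choice of the constant in $P$ such that:

i) the critical values of $P$ and the values $P(z_v)$ have modulus at most $\Lambda$;

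ii) $|P|\le20\Lambda$ on the skeleton, and $\re P(q_k)\le-7\Lambda$;

iii) the curves $P=P(q_k)-t$, $t\ge0$, starting at the points $q_k$, are disjoint, meet the skeleton only at $q_k$, and go to infinity in the cyclic order of the indices.
\end{Prop}

We call the curves in iii) the \emph{tails}.

\begin{proof}
For $R\ge CJ$ form a closed curve $\Gamma_R$ as follows. In the coordinate $\xi_k$ go counterclockwise around the square with corners $\pm R\pm iR$, starting at $R+iR$ and using the four charts \eqref{charts} for its four sides. Then pass to the coordinate $\xi_{k+1}$, move a distance $O(J)$ to the point $R+iR$, and repeat. The curves $\Gamma_R$ enclose compact sets which exhaust $X_p$.

Each point of $\Gamma_R$ is the centre of a $\xi$-disc of radius $R/2$ on which $z(\xi)$ is univalent and omits every $z_v$. By Koebe's theorems, $|z''/z'|$ and $|z'/(z-z_v)|$ are at most $8/R$ at the centre. By \eqref{SC},
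\[
P=\xi-\log z'(\xi)-\sum_v\gamma_v\log(z-z_v)+\text{const},
\qquad\text{so}\qquad
\Bigl|\frac{dP}{d\xi}-1\Bigr|\le\frac{Cn}{R}.
\]
Thus $P-\xi$ oscillates by at most $Cm(n+J)$ on $\Gamma_R$. Let $R_0$ be a large multiple of $m(n+J)$, and normalize $P=\xi_1$ at $\xi_1=-R_0$. Between that point and $\xi_1=-R$ the difference $P-\xi_1$ changes by at most $Cn\log(R/R_0)$. Hence
\begin{equation}\label{Pxi}
|P-\xi|\le R/5\quad\text{on }\Gamma_R,\qquad R\ge R_0 .
\end{equation}
By the argument principle, $P$ takes every complex value exactly $m$ times. If $X_p$ were a disc, the symmetric functions of the $m$ preimages would be bounded entire functions, hence constant, which is absurd. So $X_p=\C$ and $P$ is a polynomial of degree $m$.

Put $\Lambda=2R_0$. Inside $\Gamma_{R_0}$ we have $|P|<\Lambda$, and all the zeros of $P$ and all the $z_v$ lie there. So $\{|P|<\Lambda\}$ is connected, and therefore contains all critical points. This proves i). The point $q_k$ lies on $\Gamma_{10\Lambda}$, which encloses the rest of the skeleton, so \eqref{Pxi} gives ii). Since $dP/d\xi$ is close to $1$, the $k$th tail stays in the first chart \eqref{charts} and moves almost horizontally to the left. This gives iii).
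\end{proof}

Identify $X_0$ with $\C$. The complex dilatation of the map $X_0\to X_p$ depends holomorphically on $p$, because the vertices of $Q_b(p)$ do. Let $\chi_p:\C\to\C$ be the solution of the corresponding Beltrami equation which fixes $0$ and $1$. It provides a uniformizing coordinate on $X_p$, and we write $P_p$ for the polynomial in this coordinate.

By the Ahlfors--Bers theorem \cite[Section 5.7]{AIM}, $\chi_p(q)$ is holomorphic in $p$ for each $q$. In the interior of an end, $\chi_p$ is conformal and $\Phi$ does not depend on $p$. There \eqref{SC} shows that $P_p'(\chi_p(q))$ is holomorphic in $p$. By interpolation, so are the coefficients of $P_p'$. We define
\begin{equation}\label{up}
u_p(z)=\tfrac1\pi\im\bigl(P_p(z)-P_p(\chi_p(q_1))\bigr)+f_p(q_1).
\end{equation}
This is the imaginary part of a polynomial of degree $m$ whose coefficients are holomorphic in $p$.

\section{Rotation of the Uniformizing Map}\label{sec:rot}

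We now prove \eqref{idea}. The logarithm comes from the following lemma.

\begin{Lem}\label{escape}
Let $Q$ be a polynomial of degree $d\ge2$ whose critical values have modulus at most $\Lambda$, where $\Lambda\ge2$.

a) Start at a point where $|Q|\ge2\Lambda$, and lift by $Q$ the horizontal ray pointing away from the imaginary axis. The tangent direction of the lift has a limit and oscillates by $O(\log d)$.

b) From every point $\zeta_0$ there is a simple curve to infinity on which $\im Q\le\im Q(\zeta_0)+1$, and whose tangent direction has a limit and oscillates by $O(\log(d\Lambda))$.
\end{Lem}

\begin{proof}
a) The set $\{|Q|>\Lambda\}$ is the image of $\{|\eta|>1\}$ under a univalent map $\Psi$ with $Q(\Psi(\eta))=\Lambda\eta^d$. The lift has the direction of $\pm1/Q'=\pm\eta\Psi'(\eta)/(d\cdot Q)$. Along it $\arg\eta$ and $\arg Q$ vary by at most $\pi$, and $|\eta|\ge2^{1/d}$. It remains to use the classical distortion bound $|\log(\Psi'(\eta)/\Psi'(\infty))|\le-\log(1-|\eta|^{-2})$; see \cite{Po75}.

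b) By a) we may assume $|Q(\zeta_0)|<2\Lambda$. Put $g=\im Q(\zeta_0)+1-\im Q$, and let $V$ be the component of $\{g>0\}$ containing $\zeta_0$. It is simply connected. Let $\Psi:\Di\to V$ be conformal, with $\Psi(0)=\zeta_0$. The positive harmonic function $g\circ\Psi$ equals $1$ at the origin. It vanishes on the circle except at the preimages of infinity, of which there are at most $d$. So its Herglotz measure has an atom of mass at least $1/d$, say at $1$, and
\[
g(\Psi(t))\ge\frac1d\,\frac{1+t}{1-t},\qquad0\le t<1.
\]
Hence $\Psi(t)$ reaches the set $\{|Q|=2\Lambda\}$ while $1-t\ge1/(10d\Lambda)$. By Koebe's rotation theorem, $\arg\Psi'(t)$ varies by $O(\log(d\Lambda))$ up to the first such time. From there we continue as in a).
\end{proof}

\begin{Thm}\label{rotation}
For all $|p|\le r$ and all points $q$ of the skeleton of $X_0$,
\[
|u_p(\chi_p(q))-f_p(q)|\le CE_\lambda .
\]
\end{Thm}

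\begin{proof}
For fixed $q$ the difference is harmonic in $p$. So we may assume $|p|=r$, and we choose $a$ as in Lemma \ref{zigzag}.

$1^\circ$. Put $z=z_{x_0}+\zeta^2$ and $Q(\zeta)=P_p(z)$. The critical values of $Q$ have modulus at most $\Lambda$. Simple paths in the skeleton, with tails attached, lift to simple curves in the $\zeta$-plane. By \eqref{gamma} and \eqref{SC}, $\arg(d\Phi/d\zeta)$ equals, up to a constant, the single valued even function
\[
\Theta(\zeta)=\im Q(\zeta)+\sum_j\beta_j\log|\zeta-\zeta_j|,\qquad\beta_j\in\R,\quad\sum_j|\beta_j|\le C(1+|\lambda|).
\]
Here the $\zeta_j$ are the $O(n)$ points over the $z_v$.

Rescale $\zeta$ so that the continuum $K=\{|Q|\le20\Lambda\}$ has diameter $1$. By Pommerenke's inequality \cite{Po59}, $|Q'|\le C(\deg Q)^2\max_K|Q|\le n^C$ on $K$. Take discs of radius $n^{-C'}$ around the $\zeta_j$, with $C'$ large. Repeatedly replace two intersecting discs by the smallest disc containing both. We obtain disjoint closed discs, on each of which $Q$ oscillates by at most $1$. In particular they miss the tails. Outside their interiors,
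\begin{equation}\label{ThetaQ}
\Theta=\im Q+O(E_\lambda)\qquad\text{on }K .
\end{equation}

$2^\circ$. Put $\varrho=\pi f_p-\Theta$ on the skeleton. If $T_\zeta$ denotes turning in the $\zeta$-plane, then $T_\Phi=T_\zeta+\Delta\Theta$. So Lemma \ref{turning} gives, along simple paths,
\begin{equation}\label{rho}
\Delta\varrho=T_\zeta-T(\gamma)+\tfrac12\Delta\arg(\cdot-x_0)+O(1).
\end{equation}
Apply this to a simple path from $q_1$ to $q_k$. With the two tails attached it satisfies \eqref{umlauf}, and the tails turn by $O(\log n)$, by Lemma \ref{escape} a). With \eqref{hopf2} we get
\begin{equation}\label{rhok}
\varrho(q_k)=\varrho(q_1)+O(E).
\end{equation}

$3^\circ$. Let $q$ be given. From its cell take a shortest path of cells towards one of the zigzags belonging to $a$, and then follow that zigzag forwards. Stop on first leaving $\Om$, say through $e_k$. The first part has bounded length. Together with the $k$th spur and tail, this gives a simple curve $\Gamma$ in the $\zeta$-plane, which we orient from infinity to $q$. If $q$ lies on a spur, we use only the spur and the tail. By Lemma \ref{turning},
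\begin{equation}\label{mono}
f_p(q)\le f_p(q')+C\qquad\text{for all points $q'$ of the skeleton on }\Gamma .
\end{equation}
On every part of this path, $T(\gamma)$ and $\Delta\arg(\cdot-x_0)$ are bounded.

Let $\Gamma'$ be the curve of Lemma \ref{escape} b) starting at $q$. Let $S$ be the union of $\Gamma'$ and the discs that it meets. We claim that there is a point $q'$ of the skeleton on $\Gamma$, outside the open discs, with
\begin{equation}\label{qprime}
\im Q(q')\le\im Q(q)+2,\qquad\varrho(q')=\varrho(q_1)+O(E).
\end{equation}
If $S$ meets the tail, take $q'=q_k$. This works because $\im Q$ is constant on the tail. Otherwise let $q'$ be the first point of $\Gamma$ in $S$. Follow $\Gamma$ to $q'$. If $q'$ lies on one of the discs in $S$, follow the chord from $q'$ to the last point of $\Gamma'$ in that disc. Then follow $\Gamma'$ to infinity. The resulting curve is simple, and it turns by $O(\log n)$ after $q'$. By \eqref{umlauf}, it turns by $O(\log n)$ between $q_k$ and $q'$. Now \eqref{rho} and \eqref{rhok} give \eqref{qprime}.

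Combining \eqref{mono}, \eqref{qprime} and \eqref{ThetaQ},
\[
\pi f_p(q)\le\Theta(q')+\varrho(q')+C\le\im Q(q)+\varrho(q_1)+CE_\lambda .
\]
The opposite inequality is obtained by following the zigzag backwards and applying Lemma \ref{escape} b) to $-Q$. Since $\varrho(q_1)=\pi f_p(q_1)-\im Q(q_1)+O(E_\lambda)$, the theorem follows from \eqref{up}.
\end{proof}

\section{Mountain Passes and the Minimizer}\label{sec:pass}

\subsection{Mountain pass levels of polynomials.}

For $1\le i,j\le m$ define
\[
A(i,j;p)=\inf_\Gamma\max_\Gamma u_p ,
\]
where $\Gamma$ ranges over the paths in $\C$ from $\chi_p(q_i)$ to $\chi_p(q_j)$. Clearly
\begin{equation}\label{ultra}
A(i,j;p)\le\max\bigl(A(i,k;p),A(k,j;p)\bigr).
\end{equation}
A path $\gamma$ in $\overline\Om$ from $e_i$ to $e_j$ can be followed in the skeleton. So by Theorem \ref{rotation},
\begin{equation}\label{Af}
A(i,j;p)\le\max_\gamma f_p+CE_\lambda .
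\end{equation}

\begin{Lem}\label{subh}
The function $p\mapsto A(i,j;p)$ is continuous for $|p|\le r$ and subharmonic for $|p|<r$.
\end{Lem}

\begin{proof}
For a polynomial $P$ of degree $m$, let $c(P,z,z')$ be the infimum of $\max\im P$ over paths from $z$ to $z'$. We show that $c$ is continuous and plurisubharmonic. Outside a large disc, each component of a sublevel set of $\im P$ meets the boundary circle in a single arc. So, locally uniformly, paths may be confined to a fixed disc. This gives continuity. Proper analytic sets are removable for continuous plurisubharmonic functions, so we may assume that the critical points of $P$ are simple. It suffices to find near $(P,z,z')$ a pluriharmonic minorant of $c$ which equals $c$ at that point.

If $c$ is the value of $\im P$ at an endpoint, take that value. Otherwise there is a simple path from $z$ to $z'$ on which $\im P<c$ except at finitely many saddle points, where it passes from one descending sector to the other. There is at least one such saddle $z_*$. By the maximum principle, its two ascending sectors lie in distinct unbounded components of $\{\im P>c\}$. So there is a simple curve through $z_*$, from infinity to infinity, with $\im P>c$ except at $z_*$. Our path crosses it exactly once, so it separates $z$ from $z'$. For nearby polynomials a small deformation of this curve passes through the nearby saddle and, within the fixed disc, has its minimum there. Thus the imaginary part of this critical value is the required minorant.
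\end{proof}

\subsection{Slopes near the boundary of $N$.}

\begin{Lem}\label{sweep}
Let $p$ and $a$ be as in Lemma \ref{zigzag}.

a) If $[x,x']\subset\overline\Om$ has the direction $d_a$, then $g_p(x')\ge g_p(x)-C$ and $f_p(x')\ge f_p(x)-CE$.

b) If two boundary points are joined by a path in $\overline\Om$ on which $g_p\le c$, then they are joined by one on which $f_p\le c+CE$.
\end{Lem}

\begin{proof}
a) The first inequality follows from \eqref{normal}, since $|x'-x|\le Cn$. Suppose that the segment keeps a large constant distance from $\partial\Om$. Then a zigzag accompanies it in $\Om$ at bounded distance, and Lemma \ref{turning} gives the second inequality. In general, cut the segment at its first and last points within that distance of $\partial\Om$. At those points $f_p=g_p+O(E)$, so the first inequality handles the middle part.

b) For $x$ on the path let $B(x)$ be the set of boundary points $y=x-td_a$, $t\ge0$, with $[y,x]\subset\overline\Om$. It is not empty. By a), $g_p\le c+C$ on $B(x)$, so $f_p\le c+CE$ there. By a) again, $B(x)$ lies in one component of $\{f_p<c+C'E\}\subset\overline\Om$, for a suitable $C'$. Since the graph of $B$ is closed, this component is a locally constant function of $x$. At the two ends of the path $x\in B(x)$.
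\end{proof}

\subsection{Comparison for all slopes.}

\begin{Prop}\label{compare}
Let $|p|\le r$, and let $\gamma$ be a path in $\overline\Om$ from $e_i$ to $e_j$. Then
\[
A(i,j;p)\le\max_\gamma g_p+CE_\lambda .
\]
\end{Prop}

\begin{proof}
For $|p|=r$ this follows from Lemma \ref{sweep} b) and \eqref{Af}.

$1^\circ$. We first make $h$ smooth, by a standard approximation (compare \cite[Section 4]{DS}). Put $N_r=s(\{|p|\le r\})$. Mollify the largest convex $\eps^{-1}$-Lipschitz minorant of $\sigma$ on $\R^2$ plus $\eps^{-1}\operatorname{dist}(\xi,N)^4$, and add $\eps(1+|\xi|^2)^2$. Then use a fixed cut-off function to make the result equal to $\sigma$ near $N_r$. For small $\eps$ we get a smooth uniformly convex integrand of quartic growth. Its minimizer with the boundary values of $h$ is smooth in $\Om$. These minimizers are bounded in $W^{1,4}$. By lower semicontinuity and uniqueness, they converge uniformly to $h$.

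Fix one of them, $\tilde h$, with $|\tilde h-h|\le1$, and put $\tilde g_p=\tilde h-s(p)\cdot x$. The functions $\tilde g_p$ obey the strong maximum principle. Where $\nabla\tilde h$ is near $N_r$, the function $\tilde h$ is analytic and Corollary \ref{legendre} applies.

Move the sides $e_k$ slightly inwards, to the closed sides $I_k$ of a polygon $\Om'\Subset\Om$. Choose $\Om'$ so close to $\Om$ that projecting $\overline\Om\setminus\Om'$ to $\partial\Om'$ changes each $\tilde g_p$ by at most $\frac12$. Let $A^*(i,j;p)$ be the infimum of $\max\tilde g_p$ over paths in $\Om$ from $I_i$ to $I_j$, and put
\[
D(p)=\max_{i,j}\bigl(A(i,j;p)-A^*(i,j;p)\bigr).
\]
This function is continuous, and $D\le CE_\lambda$ for $|p|=r$. By \eqref{Af} there is $C_1$ such that
\begin{equation}\label{neigh}
A(k,l;p)\le\min_{I_k}\tilde g_p+C_1E_\lambda\qquad\text{for }l\in\{k-1,k,k+1\}.
\end{equation}
It suffices to prove that $\widetilde D=\max(D,C_1E_\lambda+1)$ is subharmonic.

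At a degenerate critical point of $\tilde g_p$ the whole Hessian vanishes, by ellipticity. If $\tilde g_p$ is constant nearby, then $\tilde h$ is affine, by analytic continuation. Otherwise the lowest nonconstant term of $\tilde g_p$ is a harmonic polynomial in suitable linear coordinates, and the zero of the Hessian is isolated. So, apart from a finite set of $p$, all critical points of $\tilde g_p$ in $\overline{\Om'}$ are nondegenerate saddles. Finite sets are removable, and we ignore these $p$.

$2^\circ$. Let $D(p_0)>C_1E_\lambda+1$, with the maximum attained at $(i,j)$. Write $g=\tilde g_{p_0}$ and $c=A^*(i,j;p_0)$. Among the indices $k$ with $\min_{I_k}g\le c+1$, define
\[
k\sim l\quad\Longleftrightarrow\quad A(k,l;p_0)<c+D(p_0).
\]
By \eqref{ultra} and \eqref{neigh} this is an equivalence relation, and neighbouring indices are equivalent. If $I_k$ and $I_l$ meet the same component of $\{g<c\}$, then $A^*(k,l;p_0)<c$, so $k\sim l$ by the definition of $D$. On the other hand $i\not\sim j$.

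For $0<\eta<\frac12$ take a path from $I_i$ to $I_j$ on which $g\le c+\eta$. Its excursions outside $\Om'$ join equivalent sides, as one sees by projecting them to $\partial\Om'$. So some subpath in $\overline{\Om'}$ joins inequivalent sides. Letting $\eta\to0$, we get a continuum $S\subset\overline{\Om'}\cap\{g\le c\}$ which meets two inequivalent sides.

Attach the index $k$ to $x\in S$ if $x\in I_k$, or if $x$ is in the closure of a component of $\{g<c\}$ which meets $I_k$. By the maximum principle every $x$ receives an index. Each point of $S$ has a neighbourhood meeting at most two components of $\{g<c\}$, so the set of points with a given index is closed. Since $S$ is connected, some point $x_*$ has two inequivalent indices $k,l$. Necessarily $g(x_*)=c$.

$3^\circ$. We bound $A^*(k,l;p)$ for $p$ near $p_0$, by joining $I_k$ to $I_l$ through a small neighbourhood of $x_*$. Outside this neighbourhood the path stays in a compact subset of $\{g<c\}$. There are three cases.

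If $x_*$ is not a critical point, then $A^*(k,l;p)\le\tilde g_p(x_*)$.

If $x_*$ is a saddle in $\Om'$, then $A^*(k,l;p)\le c(p)$, the critical value at the nearby saddle.

If $x_*$ is a saddle on $\partial\Om'$, then $A^*(k,l;p)\le c(p)+O(|p-p_0|^2)$. Here the implied constant depends on $\tilde h$, and is locally uniform in $p_0$.

Both $\tilde g_p(x_*)$ and $c(p)$ are harmonic in $p$ and equal $c$ at $p_0$. Moreover $D(p)\ge A(k,l;p)-A^*(k,l;p)$, while $A(k,l;p_0)\ge c+D(p_0)$. So, by Lemma \ref{subh}, in the first two cases $D$ is touched from below at $p_0$ by a subharmonic function. In the third case this holds up to $O(|p-p_0|^2)$.

Consequently $\widetilde D$ becomes locally subharmonic when a large multiple of $|p|^2$ is added. Its Laplacian is thus a measure whose negative part is absolutely continuous. That negative part is supported on $\{p:s(p)\in\nabla\tilde h(\partial\Om')\}$, a closed set of area zero. So it vanishes.
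\end{proof}

\begin{Cor}\label{cross}
Let $|p|\le r$, and let $\gamma,\gamma'$ be paths in $\overline\Om$ whose endpoints alternate on $\partial\Om$. Then $\min_{\gamma'}f_p\le\max_\gamma g_p+CE_\lambda$.
\end{Cor}

\begin{proof}
Let $\gamma$ join $e_i$ to $e_j$, and let $\gamma'$ join $e_k$ to $e_l$. If the two pairs share an index, use that $f_p=g_p+O(E)$ on $\partial\Om$. Otherwise the indices alternate. Follow $\gamma'$ in the skeleton from $q_k$ to $q_l$ and attach the tails. On this curve $u_p\ge\min_{\gamma'}f_p-CE_\lambda$, because $u_p$ is constant on each tail. By Proposition \ref{poly} iii), the curve meets every path from $\chi_p(q_i)$ to $\chi_p(q_j)$ extended by its tails. Hence $A(i,j;p)\ge\min_{\gamma'}f_p-CE_\lambda$, and Proposition \ref{compare} applies.
\end{proof}

\subsection{Proof of Theorem \ref{count}.}

By Theorem \ref{sturm} we must show that $|\theta(x_0)-h(x_0)|\le CE_\lambda$. We prove the upper bound for $\theta(x_0)$. The lower bound follows in the same way, on replacing $u_p,f_p,g_p,d_a$ by their negatives throughout this section.

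Let $C_2$ be large. For $|p|\le r$ let $\mathcal U(p)$ be the set of boundary points joined to $x_0$ by a path on which $f_p>f_p(x_0)-C_2E_\lambda$. Let $\mathcal V(p)$ be the set of those joined to $x_0$ by a path on which $g_p<g_p(x_0)+C_2E_\lambda$. For a fixed boundary point, both conditions are open in $p$.

Neither set is empty. If $\mathcal V(p)$ were empty, we could lower \eqref{functional} by replacing $h$ with an affine function on a component of a sublevel set of $g_p$. If $\mathcal U(p)$ were empty, a circuit of cells on which $f_p\le f_p(x_0)-C_2E_\lambda+C$ would surround $x_0$. By Theorem \ref{rotation}, its copy in the skeleton would contradict the maximum principle for $u_p$.

Suppose that $\theta(x_0)-h(x_0)$ exceeds a large multiple of $C_2E_\lambda$. Then $\mathcal U(p)$ and $\mathcal V(p)$ are disjoint. By Corollary \ref{cross}, no two points of $\mathcal U(p)$ separate two points of $\mathcal V(p)$. So $\mathcal U(p)$ lies in a smallest arc $\widehat{\mathcal U}(p)$ disjoint from $\mathcal V(p)$. Use a partition of unity in $p$ to average points of $\mathcal U(p)$, with respect to arclength on $\partial\Om$ cut open at any point of $\mathcal V(p)$. The result does not depend on the cut. It is a continuous map
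\[
\Upsilon:\{|p|\le r\}\to\partial\Om,\qquad\Upsilon(p)\in\widehat{\mathcal U}(p).
\]
In particular $\Upsilon$ has degree zero on the circle $|p|=r$.

We compute this degree in another way. Let $y_a^\pm$ be the first point of $\partial\Om$ on the ray from $x_0$ in the direction $\pm d_a$. Such exit points have the same cyclic order as the rays. On the closed arc of the circle $|p|=r$ where $a$ is nearest to $\bar p$, Lemma \ref{sweep} a) gives $y_a^+\in\mathcal U(p)$ and $y_a^-\in\mathcal V(p)$. So $\Upsilon$ omits $y_a^-$ on this arc. At its common endpoint with the arc of the next parameter $a'$, the set $\widehat{\mathcal U}(p)$ contains $\Upsilon(p)$, $y_a^+$ and $y_{a'}^+$, and omits $y_a^-$ and $y_{a'}^-$. Hence $\Upsilon$ is homotopic to the loop which goes from each $y_a^+$ to $y_{a'}^+$ avoiding $y_a^-$. By Lemma \ref{zigzag}, the directions $d_a$ go once around the circle in steps smaller than $\pi$. So this loop has degree $\pm1$, a contradiction. \qed

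\subsection{Proofs of the results in the introduction.}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an interior vertex $x_0$, and use first the weights $y_e$. Since $Z_y$ has the roots $-e^{\lambda_i}$, the variable $H(x_0)-H_{\min}$ has the law of a sum of independent Bernoulli variables $B_i$ with means $1/(1+e^{\lambda_i})$. For an integer $\mu\ge1$ put $S=\sum_{\lambda_i\ge\mu}B_i$, so that $H(x_0)\le\nu(\mu)+S$. By Theorem \ref{count},
\[
\log\Ex e^{\mu S}\le\sum_{\lambda_i\ge\mu}e^{\mu-\lambda_i}\le\sum_{j\ge0}e^{-j}\bigl(\nu(\mu+j+1)-\nu(\mu)\bigr)\le C\mu E .
\]
Also $\nu(\mu)\le h(x_0)+C\mu E$. Markov's inequality now gives
\[
\Pro\bigl(H(x_0)\ge h(x_0)+C\mu E\bigr)\le e^{-\mu^2E}.
\]
The lower tail is treated in the same way, with $\sum_{\lambda_i<-\mu}(1-B_i)$. Returning to the weights $c_e$ costs a factor $2$. There are $O(n)$ vertices and $E\ge\log n$. So the theorem follows from a union bound, with $\mu$ a large multiple of $\lceil t\rceil$.
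\end{proof}

\begin{proof}[Proof of Corollaries \ref{rate} and \ref{PT}]
The restriction of $Lh(\cdot/L)$ to $\Om_L$ is a limit shape, with $\delta=O(\log L)$ and $n\asymp L^2$. By the maximum principle, the winding is controlled by the chords of $\partial\Om_L$. Long chords have nearly the direction of the corresponding chords of the Lipschitz curve $\partial U$, and short ones span boundedly many sides. So $W=O(1)$, and Theorem \ref{main} gives Corollary \ref{rate}. In the range of Corollary \ref{PT}, the quantity $t^{3/2}L^{-1/2}$ exceeds a large multiple of $\log L$, so it dominates the error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Place $k$ Aztec diamonds of order $k$ in a horizontal row, and join consecutive ones by a single horizontal domino. Colour balance forces these dominoes, so the diamonds are tiled independently. From each boundary point a vertical ray misses the region, and the tiling by horizontal dominoes extends to the plane. Hence $W$ and $\delta$ are bounded, while $n\asymp k^3$.

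By \cite[Proposition 2.5]{Jo}, each diamond has a vertex $v$ at which the variance $V$ of $H(v)$ is at least $c_0\log k$. By Lemma \ref{real}, $H(v)$ is a constant plus a sum of independent Bernoulli variables. Tilt its law by $e^{\pm\tau H(v)}$, where $\tau=\eta V^{-1}\log k$ and $\eta$ is a small constant. This moves the mean by between $\tau V/2$ and $2\tau V$, and leaves the variance at most $2V$. By Chebyshev's inequality for the tilted law, for large $k$,
\[
\Pro\bigl(\pm(H(v)-\Ex H(v))\ge\tfrac\eta4\log k\bigr)\ge\tfrac12e^{-3\tau^2V}\ge k^{-1/2}.
\]
So $|H(v)-F(v)|\ge\frac\eta4\log k$ with probability at least $k^{-1/2}$, whatever $F(v)$ is. With probability tending to one, this happens in at least one of the $k$ diamonds.
\end{proof}

\section{Conjectures on Gas Phases and the Mean Height}\label{sec:conj}

For a periodic model with gas phases, the disc of slopes is replaced by a multiply connected domain, with one hole for each gas point. The height of a gas facet need not be fixed by the boundary values; it can be determined by a balance of fluxes. Our comparison has no exact boundary condition on the holes which expresses this balance. We expect that the conclusion remains true.

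\begin{Con}
Theorem \ref{main} holds for all periodic planar bipartite dimer models.
\end{Con}

The lower bound in Theorem \ref{sharp} comes from fluctuations and says nothing about the mean. Our argument gives the same logarithm for the mean, through the rotation of $\chi_p$, and there it may not be optimal.

\begin{Con}
For lozenge tilings of any region, and the limit shape with the same boundary values, $|\Ex H-h|$ is bounded by an absolute constant.
\end{Con}

\end{document}
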